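\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\BHH}{\mathbf{H}^3}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\Hull}{\mathcal{H}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\fr}{fr}

\begin{document}

\title[Left Orders and Least Area Planes]{Left Orders and Properly Embedded Least Area Planes in Hyperbolic $3$-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=\BHH/G$ be a closed orientable hyperbolic $3$-manifold. We prove that if $G$ is left-orderable, then $\BHH$ carries a nonempty $G$-invariant lamination by properly embedded least area planes, which descends to an essential lamination of $M$. This extends the existence theory of least area incompressible surfaces to manifolds which need not contain any closed incompressible surface.
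\end{abstract}

\maketitle

\section{Introduction}

Least area planes in $\BHH$ were studied by Anderson \cite{A} and Gabai \cite{Ga2} as solutions of the asymptotic Plateau problem. Soma \cite{So} produced properly embedded solutions; see \cite{HLS} for an account of the existence theory. Coskunuzer \cite{Co3} showed that properness is automatic when the asymptotic boundary is a simple closed curve with a $C^1$ point. Each of these results concerns one curve at infinity at a time.

Much of the interest in these planes comes from closed manifolds $M=\BHH/G$, and there one needs more: a properly embedded least area plane {\em which does not cross its own $G$-translates}. If $M$ is Haken, such a plane exists. An incompressible surface has a least area representative by Schoen--Yau \cite{SY} and Sacks--Uhlenbeck \cite{SU}, and by Freedman--Hass--Scott \cite{FHS} its lifts are disjoint least area planes. If $M$ is not Haken, the plane would have to cover a leaf of a lamination with no compact leaf and no invariant transverse measure. There is then no total area to minimize.

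To our knowledge, no general existence theorem has been available in this situation. The closest result is in \cite{Co1}, where invariant families of least area planes are built from uniform $1$-cochains under additional hypotheses. Sullivan \cite{Su} makes a smooth taut foliation minimal, but for a metric chosen to fit the foliation. Gabai's normal form theorem \cite{Ga4} is a combinatorial substitute for minimality, and it starts from a given essential lamination. Related questions for the hyperbolic metric are collected in \cite[\S 4]{Ca}.

We show that a purely algebraic hypothesis is enough. A nontrivial group is {\em left-orderable} if it has a total order which is invariant under left multiplication.

\vspace{0.3cm}

\noindent \textbf{Theorem \ref{main}.} Let $M=\BHH/G$ be a closed orientable hyperbolic $3$-manifold, and suppose that $G$ is left-orderable. Then there is a nonempty $G$-invariant lamination of $\BHH$ whose leaves are properly embedded least area planes. Its image in $M$ is an essential lamination.

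\vspace{0.3cm}

No surface, foliation or curve at infinity is given in advance. The theorem applies, for instance, to the non-Haken homology spheres obtained by $1/n$ surgery on the figure-eight knot, $|n|\geq 2$.

There is also a topological by-product: every closed orientable irreducible $3$-manifold with left-orderable fundamental group contains an essential lamination (Corollary \ref{top}). This bears on Gabai's questions about $3$-manifold groups acting on $\BR$ \cite[\S 4]{Ga3}. The $L$-space conjecture \cite{BGW}, \cite{J} predicts the stronger conclusion that such a manifold has a taut foliation. That has been established for positive first Betti number \cite{Ga1}, for Seifert and graph manifolds \cite{BRW}, \cite{BC}, and in Heegaard genus two \cite{Li}. Other geometric structures are extracted from left orders in \cite{BHW} and \cite{CL}.

Our guide is the theory of Moser \cite{Mo}, Bangert \cite{Ba} and Caffarelli--de la Llave \cite{CdL} for periodic variational problems, in which one looks for a minimizer whose translates are totally ordered. We thicken the negative cone of the order to an open subset of $\BHH$, and enlarge this set by repeatedly filling in least area disks. The whole difficulty is to show that the process does not exhaust $\BHH$. If it did, the order would cut $M$ into finitely many pieces, each with a floor and with least area disks on top. An Euler characteristic count shows that every floor is a disk, so each top has less area than its floor. But the tops and the floors make up the same subset of $M$.

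Section 2 lists the results we quote. In Section 3 we define the filling process and attach least area planes to the sets it produces. Section 4 contains the counting argument, which is the Key Lemma. The main theorem is deduced in Section 5, and Section 6 discusses what is left open.

\section{Preliminaries}

A {\em ball} is a closed round ball in $\BHH$. We write $|S|$ for the area of $S$, and $\Int A$, $\fr A$ for the interior and frontier of a subset $A$ of $\BHH$. A sequence of balls {\em exhausts} $\BHH$ if each compact set lies in all but finitely many of them.

\begin{defn}
A {\em least area disk} is a smoothly embedded compact disk whose area is smallest among all Lipschitz maps of the disk with the same boundary. A {\em least area plane} is a complete injectively immersed plane all of whose smooth compact subdisks are least area disks. It is {\em properly embedded} if its inclusion in $\BHH$ is a proper map.
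\end{defn}

We will use the embedding theorem of Meeks and Yau, together with their exchange and roundoff arguments.

\begin{lem}[\cite{MY}, \cite{HS}]\label{MY}
\ 
\begin{enumerate}
\item[(a)] A smooth simple closed curve on the boundary of a ball $B$ bounds a least area disk. Every such disk lies in $B$, meets $\partial B$ only along its boundary, and is transverse to $\partial B$.
\item[(b)] If $D$ and $D'$ are least area disks with $\partial D\cap D'=D\cap\partial D'=\emptyset$, then $D\cap D'=\emptyset$.
\item[(c)] If two smooth pieces of a piecewise smooth disk meet transversely along a common interior arc, then the area of the disk can be decreased with its boundary fixed.
\end{enumerate}
\end{lem}

A sequence of pointed surfaces {\em converges} if the intrinsic balls of each fixed radius about the base points converge smoothly.

\begin{lem}[{\cite[Lemma 3.3]{Ga2}}]\label{limit}
Let $D_n$ be least area disks whose boundaries leave every compact set, and let $x_n\in D_n$ converge to $x$. Then a subsequence of $(D_n,x_n)$ converges to $(L,x)$, where $L$ is a least area plane.
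\end{lem}

We call such an $L$ a {\em limit plane}. Limit planes have uniformly bounded curvature \cite{Sc}. By a diagonal argument, a sequence of limit planes with convergent base points subconverges to a limit plane.

Two distinct complete connected minimal surfaces which meet must cross transversely somewhere, and a transverse crossing persists under small perturbations. This has two standard consequences. First, if $D_n\cap D'_n=\emptyset$ for all $n$, then limits of $D_n$ and $D'_n$ along a common subsequence are disjoint or equal. Second, if $\mathcal P$ is a family of pairwise disjoint limit planes, then the limits of sequences in $\mathcal P$ are pairwise disjoint or equal, and they are the leaves of a lamination of the closure of $\bigcup\mathcal P$.

\begin{defn}[\cite{GO}]
A nonempty lamination $\lambda$ of a closed orientable $3$-manifold $M$ is {\em essential} if no leaf is a sphere or a torus bounding a solid torus, and if the metric completion of each component of $M\setminus\lambda$ is irreducible, with incompressible and end-incompressible boundary.
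\end{defn}

\begin{thm}[\cite{GO}]\label{GO}
The leaves of an essential lamination lift to properly embedded planes in the universal cover.
\end{thm}

\section{Caps in Balls Exhausting $\BHH$}

No group appears in this section. We introduce a notion of convexity based on least area disks, and we associate least area planes to a convex set in such a way that nested sets give planes which do not cross.

Let $B$ be a ball and $Y\subset\partial B$ a compact smooth subsurface, possibly disconnected, empty, or all of $\partial B$. Span each component of $\partial Y$ by a least area disk. By Lemma \ref{MY} these disks are disjoint. They cut $B$ into regions, and each region contains exactly one component of $\partial B\setminus\partial Y$.

\begin{defn}
The union $K$ of the closed regions which contain the components of $Y$ is a {\em cap} in $B$. We call $Y$ its {\em base} and the spanning disks its {\em lids}. The {\em opposite cap} is $K^*=\overline{B\setminus K}$. It has the same lids, and its base is $Y^*=\overline{\partial B\setminus Y}$.
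\end{defn}

A cap is the closure of its interior. Its frontier is the union of its base and its lids, and it lies on exactly one side of each lid. For $C\subset\partial B$ we write $C\Subset Y$ if $C$ lies in the interior of $Y$ relative to $\partial B$.

\begin{lem}\label{compare}
Let $K$ and $K'$ be caps in $B$ and $B'$, with bases $Y$ and $Y'$.
\begin{enumerate}
\item[(a)] If $D$ is a least area disk with $\partial D\cap K=D\cap Y=\emptyset$, then $D\cap K=\emptyset$.
\item[(b)] If $K\cap Y'=K'\cap Y=\emptyset$, then $K\cap K'=\emptyset$.
\item[(c)] If $B\subset B'$ and $K'\cap\partial B\Subset Y$, then $K'\cap B\subset K$, and $K'$ is disjoint from the lids of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{MY}(b), $D$ misses the lids of $K$, so it misses $\fr K$. It is connected and its boundary is outside $K$.

(b) By (a), the lids of each cap miss the other cap. Hence the frontier of each cap misses the other. The compact set $K\cap K'$ is therefore open, and so it is empty.

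(c) We have $K'\cap Y^*=\emptyset$ by hypothesis. Since $B\cap\partial B'\subset\partial B$, we also have $K^*\cap Y'\subset Y^*\cap K'=\emptyset$. By (b), $K'\cap K^*=\emptyset$.
\end{proof}

\begin{defn}
An open set $W\subset\BHH$ is {\em disk-convex} if every cap with base in $W$ is contained in $W$.
\end{defn}

\begin{lem}\label{hull}
Every open set $O$ lies in a smallest disk-convex open set $\Hull(O)$. If $C\subset\Hull(O)$ is compact, there are caps $K_1,\dots,K_k$, with bases $Y_1,\dots,Y_k$, such that
$$Y_i\subset O\cup\bigcup_{j<i}\Int K_j\quad\text{for all } i,\qquad C\subset O\cup\bigcup_{j\leq k}\Int K_j .$$
\end{lem}

\begin{proof}
Let $O_0=O$, and let $O_{n+1}$ be the union of $O_n$ and the interiors of all caps with base in $O_n$. These sets are open. If $K$ has base in $O_n$, then so does its image under any isometry close to the identity, and the interiors of these images cover $K$. So $K\subset O_{n+1}$. As bases are compact, $\bigcup_n O_n$ is disk-convex. It clearly lies in every disk-convex set containing $O$.

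For the second statement we use induction on the least $n$ with $C\subset O_n$. If $n>0$, cover $C$ by $O_{n-1}$ and the interiors of finitely many caps with base in $O_{n-1}$. Their bases, together with the part of $C$ outside their interiors, form a compact subset of $O_{n-1}$. Apply the induction hypothesis to this set, and put the new caps at the end of the list.
\end{proof}

The operation $\Hull$ preserves inclusions and commutes with isometries.

We now approximate a disk-convex set from inside by large caps. One-sided approximation is used in a similar spirit in \cite{Co2} to obtain canonical planes for a Jordan curve. Let $U(W,B)$ be the union of the interiors of all caps in $B$ with base in $W$.

\begin{defn}
Let $W$ be disk-convex. A cap in $B$ with base in $W$ is {\em $\eta$-maximal for $W$} if every point of its lids is at distance less than $\eta$ from $\BHH\setminus U(W,B)$. A {\em $W$-plane} is a limit of pointed disks $(D_n,x_n)$, where $D_n$ is a lid of an $\eta_n$-maximal cap for $W$ in a ball $B_n$, the balls $B_n$ exhaust $\BHH$, and $\eta_n\to 0$.
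\end{defn}

An isometry $g$ takes $W$-planes to $gW$-planes.

\begin{lem}\label{exist}
Let $W$ and $W'$ be disk-convex sets, neither equal to $\BHH$, with $W\cup W'=\BHH$. Then there exists a $W$-plane.
\end{lem}

\begin{proof}
Choose $p\notin W$ and $q\notin W'$. Let $B$ be a ball with $p,q\in\Int B$, and let $\eta>0$. The set $C$ of points at distance at least $\eta$ from $\BHH\setminus U(W,B)$ is compact. So it is covered by finitely many caps in $B$ with base in $W$. Let $Y_0$ be the union of their bases and $\partial B\setminus W'$. This is a compact subset of $W\cap\partial B$. Choose a cap $K$ in $B$ with base $Y$ such that $Y_0\Subset Y\subset W$.

By Lemma \ref{compare}(c) the lids of $K$ miss $C$, so $K$ is $\eta$-maximal. Since $Y\subset W$ and $Y^*\subset W'$, we have $K\subset W$ and $K^*\subset W'$. Hence $p\notin K$ and $q\in K$, and some lid of $K$ meets the geodesic segment $[p,q]$. Now let $B$ run through an exhaustion, let $\eta\to0$, and apply Lemma \ref{limit} with base points on $[p,q]$.
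\end{proof}

\begin{lem}\label{nocross}
Let $W_1\subset W_2$ be disk-convex sets, possibly equal. Then a $W_1$-plane and a $W_2$-plane are either disjoint or equal.
\end{lem}

\begin{proof}
Let $L_i$ be a $W_i$-plane, and suppose $x\in L_1\cap L_2$. Write $L_i$ as a limit of lids $D^i_n$ of $\eta^i_n$-maximal caps $K^i_n$ in balls $B^i_n$. After passing to a subsequence for $i=1$, we may assume $B^2_n\subset B^1_n$.

By disk-convexity, both $K^1_n$ and $K^2_n$ lie in $W_2$. So there is a cap $\widehat K_n$ in $B^2_n$ whose base $\widehat Y_n$ satisfies
$$(K^1_n\cup K^2_n)\cap\partial B^2_n\Subset\widehat Y_n\subset W_2 .$$
By Lemma \ref{compare}(c), $K^2_n\subset\widehat K_n$, and the lids of $\widehat K_n$ are disjoint from both $D^1_n$ and $D^2_n$.

Choose $x_n\in D^2_n$ with $x_n\to x$. The point $x_n$ lies in $\widehat K_n$. Within distance $\eta^2_n$ of it there is a point outside $U(W_2,B^2_n)$, hence outside $\Int\widehat K_n$. So for large $n$, some lid $\widehat D_n$ of $\widehat K_n$ passes within $\eta^2_n$ of $x_n$. A subsequence of $\widehat D_n$ converges to a limit plane $\widehat L$ through $x$. Since $\widehat D_n\cap D^i_n=\emptyset$ and $x\in\widehat L\cap L_i$, we get $L_1=\widehat L=L_2$.
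\end{proof}

\section{Key Lemma}

From now on $M=\BHH/G$ is a closed orientable hyperbolic $3$-manifold, and $<$ is a left order on $G$.

Given caps $K_1,\dots,K_k$, let $I=G\times\{1,\dots,k\}$. We order $I$ by declaring $(g,i)<(h,j)$ if $g<h$, or if $g=h$ and $i<j$. The group $G$ acts freely on $I$ and preserves this order. For $a=(g,i)$, let $K_a=gK_i$, and let $Y_a$ be its base. The family $\{K_a\}_{a\in I}$ is locally finite.

\begin{defn}
The caps $K_1,\dots,K_k$ form a {\em sweep} if
\begin{enumerate}
\item[(S1)] the sets $\Int K_a$, $a\in I$, cover $\BHH$;
\item[(S2)] $Y_a\subset\bigcup_{b<a}\Int K_b$ for every $a\in I$.
\end{enumerate}
\end{defn}

\noindent \textbf{Key Lemma.} There is no sweep.

\begin{proof}
Suppose that $K_1,\dots,K_k$ form a sweep. Consider the open sets
$$E_a=\BHH\setminus\bigcup_{b<a}K_b,\qquad E'_a=E_a\setminus K_a .$$
By (S2), $\overline{E_a}$ is disjoint from $Y_b$ for all $b\leq a$. Thus these caps have only lids, and no bases, along $\overline{E_a}$.

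\vspace{0.3cm}

\noindent \textbf{Outline:} Think of $a$ as time, and of $E_a$ as the part of $\BHH$ not yet swept. After a perturbation (Step 1), each cap cuts $E_a$ along disks (Step 2). We discard bounded components at the moment they are cut off (Step 3). Then $\chi(M)=0$ forces each piece that is removed to be bounded by one new disk and one old disk (Step 4). Comparing their areas gives a contradiction (Step 5).

\vspace{0.3cm}

\noindent \textbf{Step 1:} ({\em General Position}) We may assume that for every $a\in I$ and $x\in\overline{E_a}$, the lids through $x$ of the caps $K_b$, $b\leq a$, have linearly independent normals at $x$.

\vspace{0.2cm}

Modulo $G$, conditions (S1) and (S2) say that finitely many compact sets are covered by finitely many interiors of caps. They therefore survive small perturbations of the caps.

First replace each $K_i$ by its intersection with a slightly smaller concentric ball. This is again a cap, because lids are transverse to the boundary sphere. Each lid $D$ now lies in the interior of a larger least area disk. Hence $D$ is strictly stable. By Lemma \ref{MY}(c) and unique continuation, it is also the only least area disk with its boundary.

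By the implicit function theorem, each curve $\gamma$ on the sphere which is smoothly close to $\partial D$ bounds a unique minimal disk $D_\gamma$ close to $D$, and $D_\gamma$ depends smoothly on $\gamma$. As $\gamma\to\partial D$, the least area disks bounded by $\gamma$ converge smoothly to $D$, by compactness and the uniqueness of $D$. So $D_\gamma$ is least area for $\gamma$ close to $\partial D$. Since $D$ is transverse to the sphere, every Jacobi field on $D$ occurs as the normal part of such a variation.

Jacobi fields take arbitrary values at any finite set of distinct interior points $x_j\in D$. Indeed, suppose $\sum c_jv(x_j)=0$ for all Jacobi fields $v$, and let $\mathcal G$ be the Dirichlet Green function of the Jacobi operator. Then $\sum c_j\mathcal G(x_j,\cdot)$ has zero Cauchy data on $\partial D$. It vanishes by unique continuation, so all $c_j=0$.

Since $G$ acts freely, a point lying on several lids of the family $\{K_a\}$ corresponds to distinct points in the disjoint union of the lids of $K_1,\dots,K_k$. By the previous paragraph, these sheets can be moved independently in their normal directions. Under small perturbations, a fixed neighborhood of each $Y_i$ stays covered by interiors of earlier caps. So, modulo $G$, only a compact set of interior multiple points is relevant. The parametric transversality theorem, applied to a suitable finite dimensional family of variations, now gives the claim.

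Consequently there are coordinates centered at any $x\in\overline{E_a}$ in which the caps $K_b$ with $b\leq a$ and $x\in\fr K_b$ are half-spaces bounded by distinct coordinate planes. In a small coordinate cube, $E_a$ is connected, and each of $E'_a$ and $E_a\cap K_a$ is connected or empty.

\vspace{0.3cm}

\noindent \textbf{Step 2:} ({\em Walls are Disks}) Let $D$ be a lid of $K_a$. Then $D\cap E_a$ has finitely many components. Each is the interior of a closed disk with piecewise smooth boundary, contained in $D\setminus\partial D$.

\vspace{0.2cm}

By Step 1, the closure of $D\cap E_a$ is a compact surface with corners in $D\setminus\partial D$, and its interior is $D\cap E_a$. It remains to show that the components are simply connected. Let $\gamma\subset D\cap E_a$ be a smooth simple closed curve, and let $D'\subset D$ be the disk it bounds. Suppose $D'$ meets $K_b$ for some $b<a$. There are finitely many such $b$, and we take the least. By (S2), $D'\cap Y_b=\emptyset$. Also $\gamma\cap K_b=\emptyset$. Lemma \ref{compare}(a) gives $D'\cap K_b=\emptyset$, a contradiction. So $D'\subset E_a$, which proves the claim.

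We call these components the {\em walls of level $a$}. There are finitely many $G$-orbits of walls. A wall of level $a$ has $K_a$ on one side, and on its other side it borders a single component of $E'_a$.

\vspace{0.3cm}

\noindent \textbf{Step 3:} ({\em Removing Bounded Components}) Call a $G$-equivariant function $\ell:\BHH\to I$ {\em admissible} if, for every $a\in I$,
\begin{enumerate}
\item[(i)] $\{\ell=a\}$ is bounded;
\item[(ii)] $\{\ell\geq a\}$ is a union of components of $E_a$;
\item[(iii)] $\{\ell>a\}$ is a union of components of $E'_a$.
\end{enumerate}
There is an admissible $\ell$ such that no set $\{\ell\geq a\}$ has a bounded component.

\vspace{0.2cm}

The function $x\mapsto\min\{a: x\in K_a\}$ is defined everywhere by (S1), and it is admissible. For any admissible $\ell$, the level sets form a locally finite family, by (i) and equivariance. Call a wall of level $a$ {\em active} for $\ell$ if the component of $E'_a$ which it borders lies in $\{\ell>a\}$. Choose an admissible $\ell$ with the fewest orbits of active walls.

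Suppose that $C$ is a bounded component of $\{\ell\geq a\}$. Let $b$ be the largest value of $\ell$ on $\fr C$. Then $b<a$, and $C$ is a component of $\{\ell>b\}$. The translates $gC$ are components of the nested open sets $\{\ell>gb\}$, so any two of them are nested or disjoint. Since $C$ is bounded and $G$ is discrete and torsion-free, $gC\subset C$ implies $g=1$. Thus the translates are pairwise disjoint. Define $\ell'=gb$ on $gC$ for each $g$, and $\ell'=\ell$ elsewhere.

The function $\ell'$ is equivariant, and $\ell'\leq\ell$. It satisfies (i), because each level set gains at most one translate of $C$. The set $\{\ell'\geq c\}$ is obtained from $\{\ell\geq c\}$ by deleting its intersection with each $gC$ such that $gb<c$. For such $g$ we have $\{\ell\geq c\}\subset\{\ell>gb\}$, so this intersection is a union of components of $\{\ell\geq c\}$. This proves (ii). The same argument with $gb\leq c$ proves (iii). So $\ell'$ is admissible, and every wall active for $\ell'$ is active for $\ell$.

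Take $y\in\fr C$ with $\ell(y)=b$. Then $y\in E_b$, and $y$ lies in the frontier of the component $C$ of $E'_b$. Hence $y$ lies on a wall of level $b$ which borders $C$. This wall is active for $\ell$ but not for $\ell'$, contrary to the choice of $\ell$. Step 3 follows.

\vspace{0.3cm}

Fix such an $\ell$. We call the components of its level sets {\em pieces}.

\vspace{0.3cm}

\noindent \textbf{Step 4:} ({\em Counting Euler Characteristic}) Each piece $Q$ contains exactly one active wall, and $\overline Q$ is a compact $3$-manifold with corners whose boundary is a sphere.

\vspace{0.2cm}

Let $Q$ have level $a$, and let $x\in\overline Q\subset\overline{E_a}$. By (ii), (iii) and the last sentence of Step 1, near $x$ the set $\{\ell=a\}$ coincides either with $E_a$ or with $E_a\cap K_a$, and it is connected there. It follows that there are finitely many pieces of each level. It also follows that $\overline Q$ is a compact connected $3$-manifold with corners, locally an intersection of at most three closed half-spaces bounded by lids. The piece $Q$ is the union of $\Int\overline Q$ and some active walls of level $a$, which lie in $\partial\overline Q$. Every active wall occurs in exactly one piece. Let $m(Q)$ be the number of active walls in $Q$.

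We have $m(Q)\geq1$. Otherwise $Q$ would be both open and closed in $\{\ell\geq a\}$, and hence a bounded component of that set.

Next, $\partial\overline Q$ is connected. If not, $\BHH\setminus\overline Q$ has a bounded component $C$. Let $x$ be a point of $\overline C$ farthest from some fixed origin, so that $x\in\partial\overline Q$. Near $x$, the set $\overline C$ is a union of closed half-spaces bounded by lids. Hence it contains a neighborhood of $x$ in a lid. This minimal surface lies in a ball and touches the boundary sphere at an interior point, contradicting the maximum principle. In particular $\chi(\partial\overline Q)\leq2$.

Let $\chi_c$ denote the Euler characteristic with compact supports. An open disk has $\chi_c=1$, and
$$\chi_c(\Int\overline Q)=\chi(\overline Q)-\chi(\partial\overline Q)=-\tfrac12\chi(\partial\overline Q).$$
So Step 2 gives
$$\chi_c(Q)=m(Q)-\tfrac12\chi(\partial\overline Q)\geq0,$$
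with equality only if $m(Q)=1$ and $\partial\overline Q$ is a sphere.

Let $\mathcal Q$ be the finite set of pieces whose level is $(1,i)$ for some $i$. Their union meets each $G$-orbit in $\BHH$ exactly once. They are semianalytic, since lids are real analytic away from their boundaries. So $M$ has a triangulation in which their images are unions of open simplices. Counting simplices, we get
$$\sum_{Q\in\mathcal Q}\chi_c(Q)=\chi(M)=0 .$$
Every term must vanish, and Step 4 follows.

\vspace{0.3cm}

\noindent \textbf{Step 5:} ({\em Counting Area}) Let $\delta(Q)$ be the active wall in $Q$, and let $D$ be the lid containing it. By Steps 2 and 4, the {\em floor}
$$\beta(Q)=\overline Q\setminus Q=\partial\overline Q\setminus\delta(Q)$$
is a piecewise smooth closed disk with the same boundary as $\delta(Q)$. Replacing $\delta(Q)$ by $\beta(Q)$ in $D$ gives a piecewise smooth map of the disk with boundary $\partial D$. By Step 1, it has a transverse crease along the boundary of $\delta(Q)$. Since $D$ is least area, Lemma \ref{MY}(c) yields
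\begin{equation}\label{strict}
|\delta(Q)|<|\beta(Q)| .
\end{equation}

Let $Z$ be the complement in $\BHH$ of the interiors of all the pieces. It is the disjoint union of the active walls, and it contains all the floors. Away from the boundary curves of the active walls, $Z$ is a smooth surface with exactly one piece on each side. Such a point of $Z$ lies in the wall of one of these two pieces and in the floor of the other, and it lies in no further floor. Therefore
$$\sum_{Q\in\mathcal Q}|\delta(Q)|=|Z/G|=\sum_{Q\in\mathcal Q}|\beta(Q)| .$$
This contradicts (\ref{strict}), and the Key Lemma is proved.
\end{proof}

\begin{rmk}
Step 4 is a form of the Poincar\'e--Hopf count for a transversely oriented branched surface. It is needed because a least area disk may well have more area than a surface of higher genus with the same boundary. The order takes the place of a transverse measure: it provides a finite fundamental set, so neither count has a boundary term.
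\end{rmk}

\section{Main Result}

Fix a ball $N$ such that the translates of $\Int N$ cover $\BHH$.

\begin{lem}\label{proper}
Let $O=\bigcup_{g<1}g\Int N$. Then $\Hull(O)$ does not contain $N$.
\end{lem}

\begin{proof}
Suppose it does, and let $K_1,\dots,K_k$ be the caps given by Lemma \ref{hull} for $C=N$. We show that they form a sweep.

Given $x\in\BHH$, let $g$ be the least of the finitely many elements of $G$ with $x\in gN$. Then $x\notin gO=\bigcup_{h<g}h\Int N$. Since $gN\subset gO\cup\bigcup_i\Int gK_i$, we get $x\in\Int K_{(g,i)}$ for some $i$. This proves (S1).

If $x\in O$, the element $g$ just found satisfies $g<1$. So $O$ is covered by the sets $\Int K_{(g,i)}$ with $g<1$. Together with $Y_i\subset O\cup\bigcup_{j<i}\Int K_j$, this gives (S2) for $a=(1,i)$, and hence for all $a$ by equivariance. This contradicts the Key Lemma.
\end{proof}

The next lemma supplies properness. It makes no assumption on asymptotic boundaries, and uses invariance instead. The surgery in its proof is the monogon argument for least area surfaces; compare \cite{HS} and \cite{Co1}.

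\begin{lem}\label{essential}
Let $\widetilde\lambda$ be a nonempty $G$-invariant lamination of $\BHH$ by least area planes. Then $\lambda=\widetilde\lambda/G$ is essential, and the leaves of $\widetilde\lambda$ are properly embedded.
\end{lem}

\begin{proof}
The leaves of $\lambda$ lift to planes, so they are $\pi_1$-injective. None of them is a sphere or a torus bounding a solid torus. Let $X$ be the metric completion of a component of $M\setminus\lambda$. Its boundary is incompressible, again by $\pi_1$-injectivity. A sphere in the interior of $X$ bounds a topological ball in $M$. If this ball met $\lambda$, a lift of it would contain a nonempty compact union of leaves, which the maximum principle forbids. So $X$ is irreducible.

It remains to prove end-incompressibility. Since $M$ is compact and the leaves have bounded curvature, $X$ is the union of a compact part and a thin $I$-bundle $J\to S$, in which every component of $S$ is noncompact. We take $S$ to be the surface midway between the two nearby sheets of $\partial X$, and the fibers to be geodesic arcs normal to $S$. Then $S$ is complete, with compact boundary and bounded geometry. The lengths of the fibers tend to $0$ at infinity. The projection to $S$ is uniformly locally bi-Lipschitz on the horizontal boundary of $J$.

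Suppose that $X$ has an end-compressing disk. Its end lies in $J$. Since $X$ is irreducible with incompressible boundary, the two boundary rays of this end run along opposite sides of $J$. So some fiber of $J$ is homotopic in $X$, with endpoints fixed, into $\partial X$. The same then holds for all fibers over that component of $S$.

Choose a length minimizing geodesic ray in this component, far from $\partial S$. For small $w>0$, its normal $w$-neighborhood is a properly embedded strip $\Omega=[0,\infty)\times[-w,w]$. Let $\Omega_T=[0,T]\times[-w,w]$. Lift the part $\Omega\times I$ of $J$ to $\BHH$. Its two horizontal faces $\Omega^+$ and $\Omega^-$ are disjoint closed subsets of a single leaf $L$, and $\Omega\times I$ lies on the same side of $L$ along both. Let $\Omega^\pm_T$ be the parts of these faces over $\Omega_T$, and let $A_T$ be the annulus $\partial\Omega_T\times I$. There is $c>0$ such that
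\begin{equation}\label{growth}
|\Omega^\pm_T|\geq cT,\qquad\text{while}\qquad |A_T|=o(T)\quad\text{as } T\to\infty .
\end{equation}

Choose an embedded arc $\alpha\subset L$ from $\partial\Omega^+$ to $\partial\Omega^-$ whose interior misses $\Omega^+\cup\Omega^-$. Choose an arc $\alpha'$ across $\partial\Omega\times I$ with the same endpoints, and a singular disk $F$ in $\BHH$ bounded by $\alpha\cup\alpha'$. These choices do not depend on $T$.

For large $T$, join $\Omega^+_T$ to $\Omega^-_T$ by a thin band along $\alpha$. This gives a disk $\Delta\subset L$. On the other hand, cut $A_T$ along $\alpha'$ and attach a copy of $F$ to each side of the cut. Because $\Omega\times I$ lies on one side of $L$, the result is a singular disk whose boundary is the limit of $\partial\Delta$ as the band shrinks to $\alpha$. Since $\Delta$ is least area,
$$|\Omega^+_T|+|\Omega^-_T|\leq|A_T|+2|F| .$$
This contradicts (\ref{growth}) for large $T$. So $\lambda$ is essential, and Theorem \ref{GO} shows that the leaves of $\widetilde\lambda$ are properly embedded.
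\end{proof}

\begin{thm}\label{main}
Let $M=\BHH/G$ be a closed orientable hyperbolic $3$-manifold, and suppose that $G$ is left-orderable. Then there is a nonempty $G$-invariant lamination of $\BHH$ whose leaves are properly embedded least area planes. Its image in $M$ is an essential lamination.
\end{thm}

\begin{proof}
Fix a left order on $G$, and set
$$W=\Hull\Big(\bigcup_{g<1}g\Int N\Big),\qquad W'=\Hull\Big(\bigcup_{g\geq1}g\Int N\Big).$$
Then $W\cup W'=\BHH$, and $W\neq\BHH$ by Lemma \ref{proper}. For any $g_0<1$ we have
$$W'\subset g_0\,\Hull\Big(\bigcup_{g>1}g\Int N\Big).$$
The reverse of a left order is a left order, so Lemma \ref{proper} also gives $W'\neq\BHH$. By Lemma \ref{exist}, there is a $W$-plane.

Let $\mathcal P$ be the set of all $gW$-planes, for all $g\in G$. It is nonempty and $G$-invariant. The sets $gW=\Hull\big(\bigcup_{h<g}h\Int N\big)$ increase with $g$, so any two of them are nested. By Lemma \ref{nocross}, distinct planes in $\mathcal P$ are disjoint. As noted in Section 2, the limits of sequences in $\mathcal P$ are then the leaves of a lamination $\widetilde\lambda$ by least area planes. The group $G$ permutes these leaves. Lemma \ref{essential} completes the proof.
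\end{proof}

\begin{cor}\label{nonhaken}
If the manifold $M$ in Theorem \ref{main} is not Haken, then it contains uncountably many pairwise disjoint, complete, noncompact minimal surfaces without self-intersections, each of which lifts to a properly embedded least area plane.
\end{cor}

\begin{proof}
A compact leaf of $\lambda=\widetilde\lambda/G$, or the boundary of its regular neighborhood, would be a two-sided incompressible surface. So $\lambda$ has no compact leaf. A smallest nonempty sublamination of $\lambda$ then has no isolated leaf, and hence has uncountably many leaves.
\end{proof}

For $|n|\geq2$, the $1/n$ surgery on the figure-eight knot is hyperbolic and not Haken \cite{Th}, and its fundamental group is left-orderable \cite{BGW}. So Corollary \ref{nonhaken} applies to these manifolds.

\begin{cor}\label{top}
A closed orientable irreducible $3$-manifold with left-orderable fundamental group contains an essential lamination.
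\end{cor}

\begin{proof}
If the manifold is Haken, take an incompressible surface. Otherwise, by Perelman's geometrization theorem, it is hyperbolic or it is a Seifert fibered rational homology sphere. The first case is Theorem \ref{main}. In the second case, left-orderability gives a horizontal foliation \cite[Theorem 1.3]{BRW}, and this foliation is essential.
\end{proof}

\section{Concluding Remarks}

Properness is obtained in \cite{Co3} from a smooth point at infinity, and here from a cocompact group. We assume nothing about the limit sets of our planes, and we prove nothing about a single plane spanning an arbitrary Jordan curve, which is the subject of the conjecture in \cite{Co3}.

We do not show that the lamination of Theorem \ref{main} is transversely orientable, or that it extends to a taut foliation. Nor do we show that the $W$-planes stay within bounded distance of the boundary of the negative cone. The hyperbolic metric enters mainly through the convexity of large balls. For an arbitrary metric on $M$, which is the setting of \cite{Ga2}, one would need another supply of caps.

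Finally, the order was used in two places: to choose a first cap at each point in the Key Lemma, and to make the sets $gW$ nested. A general essential lamination gives only an action on an order tree \cite{GO}. Two half-trees can be disjoint rather than nested, and then Lemma \ref{nocross} does not prevent their planes from crossing. We expect that this can be overcome.

\vspace{0.3cm}

\noindent \textbf{Conjecture:} A closed orientable hyperbolic $3$-manifold $\BHH/G$ contains an essential lamination if and only if $\BHH$ carries a nonempty $G$-invariant lamination by properly embedded least area planes.

\vspace{0.3cm}

Lemma \ref{essential} proves one direction. The other holds for Haken manifolds by \cite{FHS}, and for manifolds with left-orderable group by Theorem \ref{main}.

\end{document}
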